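\documentclass[twocolumn,prl,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Spin Gap Down to the Isotropic Point\\
       for the Spin-$\frac12$ $XXZ$ Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the spin-$\frac12$ $XXZ$ antiferromagnet on the square
lattice has a spin gap, and a plateau at zero magnetization, for all
anisotropies $\Delta$ slightly above 1 and for all $\Delta\ge1.4$. In
three or more dimensions we prove this for every $\Delta>1$. Near the
isotropic point the gap lies between two positive powers of $\Delta-1$,
so the gapped N\'eel phase ends exactly at $\Delta=1$. The
square-lattice result near $\Delta=1$ takes as input the recent
computer-assisted proof of N\'eel order in the Heisenberg model.
\end{abstract}
\maketitle

The easy-axis $XXZ$ antiferromagnet is a standard test for methods that
start from the N\'eel state. Bishop, Hale, and Xian \cite{bhx} followed
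the coupled-cluster solutions for the square lattice to their
terminating points. They found power-law singularities, absent for the
chain, and estimated a critical anisotropy $\Delta_c\approx0.92$. They
left open whether $\Delta_c$ is really 1, as in spin-wave theory
\cite{and}, and how the gap behaves nearby. Later numerical work
\cite{num} points firmly to a gap that closes at $\Delta=1$.

Rigorous work has mostly concerned order. Infrared bounds
\cite{dls,kls} give N\'eel order in dimensions $d\ge3$, and on the
square lattice for $\Delta\ge1.47$ \cite{kk}. Chadha {\it et al.}\
\cite{cha} have certified it at a discrete set of anisotropies that
includes $\Delta=1$, and Mishra and Senthilkumar \cite{ms} have
extended the isotropic result to all energy-minimizing states. As far
as we know, a gap for $d\ge2$ has been proved only for large $\Delta$,
by expansions about the Ising limit \cite{exp}.

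In this article we prove a spin gap arbitrarily close to the isotropic
point. In a loop representation the magnetization is carried by long
loops. We show that any easy-axis anisotropy locks the spin of a long
loop to the surrounding N\'eel order, and that locked loops leave no
room for a net magnetization. Obtaining a gap by suppressing winding
paths is an idea used in Ref.~\cite{alssy}, where a strong external
staggered field does the suppressing.

The Hamiltonian is
\begin{equation}
 H=\sum_{\langle xy\rangle}\Big[\Delta s^z_xs^z_y
   +\tfrac12(s^+_xs^-_y+s^-_xs^+_y)\Big],
\end{equation}
on the periodic hypercubic lattice of even side $L$, with $N=L^d$ sites
and $d\ge2$. Let $E_g$ be the ground-state energy, $E_M$ the lowest
energy with $s^z_{\rm total}=M$, and $\epsilon=\Delta-1$.

{\it Theorem.} For each $d$ there are $\epsilon_0,c,C,p>0$ with the
following properties. Let $\Delta>1$, and if $d=2$ let either
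$\epsilon\le\epsilon_0$ or $\Delta\ge1.4$. Then there is
$\mu(\Delta)>0$ such that, for all sufficiently large even $L$ and all
$M$,
\begin{equation}
 E_M-E_g\ge\mu(\Delta)\,|M|. \label{gap}
\end{equation}
For $\epsilon\le\epsilon_0$ one can take $\mu=c\epsilon^p$, and for
large $L$
\begin{equation}
 c\,(\Delta-1)^p\le E_1-E_g\le C\,(\Delta-1)^{1/2}. \label{two}
\end{equation}

By Eq.~(\ref{gap}), a uniform longitudinal field smaller than $\mu$
leaves the ground state unchanged. Below, $c$ and $C$ are positive
constants that depend only on $d$ and on an upper bound for $\Delta$.
Subscripts show any further dependence.

We first pass to the frame of the N\'eel state, with Pauli matrices
$X_x=2(-1)^xs^x_x$, $Y_x=2s^y_x$, and $Z_x=2(-1)^xs^z_x$, where $(-1)^x$
is the sublattice sign. Then
\begin{equation}
 H=-\tfrac14\sum_{\langle xy\rangle}(\Delta Z_xZ_y+X_xX_y-Y_xY_y).
 \label{rot}
\end{equation}
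Write $\nabla_eZ=Z_x-Z_y$ for a bond $e=\langle xy\rangle$. Gaussian
domination \cite{dls,kls} is the operator inequality
\begin{equation}
 \sum_eg_e\nabla_eZ\le H-E_g+\frac2\Delta\sum_eg_e^2. \label{gd}
\end{equation}
It is usually stated for gradients $g$, and follows for all real $g$ by
orthogonal projection.

Let $Z_{x,R}$ be the average of $Z$ over the cube of side $R$ with
corner $x$. For $0<\delta\le1$, we say that property $P(R,\delta)$
holds if, for all large even $L$ and all states,
\begin{equation}
 \langle H\rangle\le E_g+\delta N\ \Longrightarrow\
 \frac1N\sum_x\langle Z_{x,R}^2\rangle\ge0.002. \label{P}
\end{equation}
The lower bounds in the theorem follow from two statements, which we
prove in turn.

(A) There are $R_0$ and $p'$, depending only on $d$ and the upper bound
for $\Delta$, such that $P(R,\delta)$ with $R\ge R_0$ implies
Eq.~(\ref{gap}) with $\mu=c(\delta\epsilon)^{p'}$.

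(B) For every $R$, $P(R,\delta)$ holds with $\delta=c_R\epsilon$ if
$d\ge3$; with $\delta=c_R$ if $d=2$ and $\Delta\ge1.4$; and with
$\delta=\epsilon^{p_R}$ if $d=2$ and $0<\epsilon\le\epsilon_R$.

For (A) we use the loop representation \cite{loop}. In the basis
$Z_x=\eta_x=\pm1$ we have $H={\rm const}-\frac12\sum_eT_e$. Here $T_e$
annihilates $+-$ and $-+$, and on the pair $++,--$ it has diagonal
entries $\Delta$ and off-diagonal entries 1. Expanding
${\rm Tr}\,e^{-\beta H}$ places {\it marks} on each bond at Poisson rate
$\frac12$ in periodic imaginary time. A mark makes a {\it cut} in each
of the two world lines. It joins the two lower ends to each other, and
likewise the two upper ends. This produces closed loops $\Gamma$, each
with a spin $\eta_\Gamma$. A mark has weight $\Delta$ if the spins above
and below it agree, and weight 1 otherwise. We write $\mathbb P$ and
$\mathbb E$ for the resulting probability and expectation. Given the
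marks, the loop spins form an Ising ferromagnet with weight
\begin{equation}
 \prod_{{\rm cuts}\ i}(1+\tau\chi_i),\qquad
 \tau=\frac{\sqrt\Delta-1}{\sqrt\Delta+1}, \label{ising}
\end{equation}
where $\chi_i$ is the product of the spins on the two sides of cut $i$.

Summing over spins gives the marks the weight
$\sum_D\epsilon^{|D|}2^{n(D)}$. Here $D$ runs over subsets of the marks,
and $n(D)$ counts the classes of loops when those above and below each
mark in $D$ are identified. A new mark placed in $D$ lowers $n(D)$ by 0
or 1, and taking it out of $D$ raises $n(D)$ by 0 or 1. Adding a mark
therefore multiplies the weight by a factor between $\frac12$ and
$2\Delta$. Hence the number $n_A$ of marks in a union $A$ of bond-time
intervals of total length $|A|$ obeys the Poisson bounds
\begin{equation}
 \mathbb P(n_A=0)\le e^{-|A|/4},\qquad
 \mathbb E\,e^{2n_A}\le e^{C|A|}. \label{poi}
\end{equation}

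We also need an exponential moment bound. Let $V_t(\eta)$ and
$F_t(\eta)$ be real and piecewise continuous in $t$. Let ${\cal J}[F]$
be the sum of $F_t(\eta(t+))-F_t(\eta(t-))$ over the jump times of the
history $\eta(t)$. Suppose that $V_t\le H-E_g+w_t$ as operators, and
that flipping both spins of $e$ changes $F_t$ by at most $f_e(t)\le1$.
Then
\begin{equation}
 \mathbb E\,e^{\int V_t\,dt+{\cal J}[F]}
 \le2^N\exp\int\Big(w_t+\sum_ef_e^2\Big)dt. \label{mom}
\end{equation}
Indeed, the left side is the trace of the time-ordered exponential of
$V_t+E_g-e^{F_t}He^{-F_t}$, divided by
${\rm Tr}\,e^{-\beta(H-E_g)}\ge1$. As in Davies's method \cite{dav}, the
growth rate of its norm is at most the top eigenvalue of the symmetric
part of the generator. That part is $V_t-(H-E_g)$ plus a matrix whose
nonzero entries are at most $\frac12(\cosh f_e-1)$. The latter has row
sums, and hence norm, at most $\sum_ef_e^2$. Values at a fixed time are
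brought into this form by the identity
\begin{equation}
 G(\eta(t_0))=\frac1T\int_{t_0}^{t_0+T}\!G(\eta(t))\,dt+{\cal J}[hG],
 \label{time}
\end{equation}
where $h(t)=(t-t_0-T)/T$ on the interval and $h=0$ elsewhere.

We now set up the geometry. Put $\theta=1/8000$, let $r$ be a large
integer, and define
\begin{equation}
 r_j=32^jr,\quad n=2^J,\quad \ell=r_J=rn^5,\quad s=\ell/8.
\end{equation}
The choice of $r$ will not depend on $\epsilon$ or $\delta$, while that
of $J\ge1$ will. We take $L,\beta\ge4\ell$, with $\beta$ a multiple of
$s$, and use the maximum norm for distances.

A {\it $j$-cube} $Q$ is a space-time cube of side $r_j$ with integer
corners. We write $\eta_Q$ for the average spin on its initial time
slice. A {\it tree} in a $J$-cube is obtained by choosing two disjoint
$(J-1)$-cubes in it, two disjoint $(J-2)$-cubes in each of these, and so
on. Its $n$ final 0-cubes are its {\it leaves}. Such trees are a
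standard device in percolation theory \cite{rath}. Their number is at
most
\begin{equation}
 \prod_{j=1}^Jr_j^{\,2(d+1)2^{J-j}}\le r^{Cn}. \label{count}
\end{equation}
A 0-cube is {\it regular} if each of its bonds carries a mark in it and
it contains at most $K=r^{d+2}$ cuts.

Divide space-time by a rectangular grid into {\it cells} of duration $s$
whose spatial sides are even and lie in $[s,2s]$. Cells are adjacent if
they touch, even at a corner. To each cell $B$ assign a $J$-cube $Q(B)$
centered within distance 1 of the center of $B$. It contains $B$ and all
adjacent cells.

A loop is {\it long} if its diameter is at least $s$, and {\it short}
otherwise. A long loop $\Gamma$ that meets $B$ meets every leaf of some
tree in $Q(B)$. To see this, take a point of $\Gamma$ in $B$ and a second
point of $\Gamma$ at distance $2r_{J-1}=s/2$ from it. Choose
$(J-1)$-cubes centered within distance 1 of these points. They are
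disjoint and lie in $Q(B)$. Repeat the step from each of the two points
with distance $2r_{J-2}$, and so on. We fix such a tree $U(\Gamma,B)$ by
a rule that uses only the marks.

A cell $B$, with $Q=Q(B)$, is {\it bad} if one of the following occurs,
and {\it good} otherwise.

(i) The mean of $|\eta_b|$ over the $\nu=(\ell/r)^{d+1}$ 0-cubes $b$
that tile $Q$ is less than $7\theta$.

(ii) The leaves $b$ of some tree in $Q$ have
$\sum_b|\eta_b-\eta_Q|>\theta n$.

(iii) Some tree in $Q$ has more than $\theta n$ irregular leaves.

(iv) For some long loop $\Gamma$ meeting $B$, the regular leaves $b$ of
$U(\Gamma,B)$ have $\sum_b\eta_\Gamma\eta_b\le-4\theta n$.

For each type we now bound the probability that it occurs in all of $q$
given cells whose cubes $Q(B)$ are disjoint.

For type (i), set $R_0=2000dr$. Take for the moment a large torus with
side divisible by $\ell$, and tile it by spatial cubes $b$ of side $r$,
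with averages $Z_b$. A cube of side $R$ is a union of tiles, apart from
a fraction at most $2dr/R\le0.001$ of its sites. Since
$|Z_{x,R}|\ge Z_{x,R}^2$, the low-energy states in Eq.~(\ref{P}) have
mean $\langle|Z_b|\rangle$ at least $8\theta$. Thus
\begin{equation}
 \delta\sum_b(8\theta-|Z_b|)\le H-E_g, \label{glob}
\end{equation}
because in all other states the right side exceeds $\delta N$.

Let $H_\ell$ be the Hamiltonian of an open spatial cube of side $\ell$,
and $W$ the part of the left side of Eq.~(\ref{glob}) inside it. Cutting
the torus into such cubes changes $H$ by at most $C\ell^{d-1}$ per cube.
So the lowest eigenvalue of $H_\ell-W$ is at least that of $H_\ell$ minus
$C\ell^{d-1}$. Cutting out $q'$ disjoint cubes from any torus now gives
\begin{equation}
 W_1+\dots+W_{q'}\le H-E_g+Cq'\ell^{d-1}. \label{loc}
\end{equation}
Let $\Psi$ be the sum of $8\theta-|\eta_b|$ over the $q\nu$ space-time
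tiles. By Eq.~(\ref{time}), $\delta\Psi=\int V_t\,dt+{\cal J}[F]$. Here
$rV_t$ has the form of the left side of Eq.~(\ref{loc}), and
$f_e\le4\delta r^{-d}$, with $f_e=0$ unless $e$ touches one of the cubes.
Our event forces $\Psi>\theta\nu q$. By Eq.~(\ref{mom}) its probability
is at most
\begin{equation}
 2^N\exp\{-q[\delta\nu(\theta-C/r)-C\ell^d]\}\le2^Ne^{-qn},
 \label{b1}
\end{equation}
if $r$ is large and $\ell\ge C_r/\delta$.

For type (ii), fix a tree in each cube and a sign for each leaf, and let
$\Phi=\sum\pm(\eta_b-\eta_Q)$, summed over all $qn$ leaves. Telescoping
writes $\Phi$ as a sum of terms $\eta_{Q''}-\eta_{Q'}$, where $Q''$ is a
child of a $j$-cube $Q'$, with coefficients of modulus at most $2^j$.
Apply Eq.~(\ref{time}) to express both slice averages through time
averages over the duration of $Q'$. (For the child, whose slice may lie
inside that interval, the identity holds with $h$ increased by 1 before
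the slice.)

The difference of the two spatial averages equals
$\sum_eg_e\nabla_e\eta$ with $|g_e|\le Cr_j^{1-d}$ and support in $Q'$.
To find $g$, deform one uniform distribution into the other one
coordinate at a time, and take cumulative sums along that coordinate.
Altogether,
\begin{equation}
 \Phi=\int\sum_eg_e(t)\nabla_e\eta\,dt
      +{\cal J}\Big[\sum_x\phi_x(t)\eta_x\Big].
\end{equation}
The contributions of level $j$ to $g$ and $\phi$ are bounded by
$C2^jr_j^{-d}$ and supported in $q2^{J-j}$ disjoint $j$-cubes. Since
$d\ge2$, their $L^2$ norms are at most
\begin{equation}
 C\big(qn\,2^jr_j^{1-d}\big)^{1/2}\le C4^{-j}(qn/r)^{1/2}.
\end{equation}
Summing over $j$ and using Eqs.~(\ref{gd}) and (\ref{mom}), we obtain
$\mathbb E\,e^{\sqrt r\,\Phi}\le2^Ne^{Cqn}$. After summing over trees and
signs, the probability is at most
\begin{equation}
 2^N\big(2^nr^{Cn}e^{Cn-\theta n\sqrt r}\big)^q\le2^Ne^{-qn}
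 \label{b2}
\end{equation}
for large $r$.

For type (iii), suppose that $n'$ given disjoint 0-cubes are irregular.
Either at least half of them have a bond without marks, or they contain
at least $Kn'/2$ cuts in all. By Eq.~(\ref{poi}) this has probability at
most
\[
 2^{n'}(dr^de^{-r/4})^{n'/2}+e^{(Cr^{d+1}-K/2)n'}\le e^{-rn'/10}
\]
for large $r$. Summing over trees and subsets of leaves gives the bound
\begin{equation}
 \big(2^nr^{Cn}e^{-\theta nr/10}\big)^q\le e^{-qn}. \label{b3}
\end{equation}
We now fix $r$ large enough for Eqs.~(\ref{b1}), (\ref{b2}), and
(\ref{b3}).

Type (iv) is where the anisotropy locks the loops. Condition on the
marks. Only loops that meet a regular 0-cube can be responsible, and
each $Q$ has at most $2K\ell^{d+1}$ of them. Fix one such loop for each
cell, and put $\alpha=\theta\tau^K$.

In a regular leaf $b$, every point can be reached from $\Gamma$ by moving
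along world lines and across marks inside $b$. Hence $\eta_\Gamma\eta_b$
is an average of monomials in the variables $\chi_i$ of the cuts in $b$.
Regard these as formal variables with $\chi_i^2=1$, and let
$\Pi_b=\prod_{i\in b}(1+\tau\chi_i)$. Every coefficient of $\Pi_b$ lies
in $[\tau^K,1]$, and multiplication by a monomial permutes the
coefficients. So each coefficient of $\Pi_b(1-\alpha\eta_\Gamma\eta_b)$
lies between zero and the corresponding coefficient of $\Pi_b$. Distinct
leaves contain distinct cuts. As in Griffiths's inequality \cite{gri},
every monomial has a nonnegative sum over the loop spins. From
Eq.~(\ref{ising}) we conclude that
\begin{equation}
 \mathbb E\Big[\prod_b(1-\alpha\eta_\Gamma\eta_b)\,\Big|\,
 {\rm marks}\Big]\le1, \label{key}
\end{equation}
where the product runs over the regular leaves of all $q$ trees, each
with its own loop.

Since $1-z\ge e^{-z-z^2}$ for $|z|\le\frac12$, the product is at least
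$e^{3\alpha\theta nq}$ if all the chosen loops satisfy (iv). The
probability is therefore at most
\begin{equation}
 \big(2K\ell^{d+1}e^{-3\alpha\theta n}\big)^q\le e^{-\alpha\theta nq},
 \label{b4}
\end{equation}
provided that $n\ge C_r\alpha^{-2}$.

Any set ${\cal A}$ of bad cells contains at least $|{\cal A}|/C$ cells of
one type with disjoint cubes, and there are $4^{|{\cal A}|}$ assignments
of types. Let $n$ be the least power of 2 above
$C_r(\alpha^{-2}+\delta^{-1})$, with $C_r$ large. The four bounds then
give
\begin{equation}
 \mathbb P(\mbox{all cells of ${\cal A}$ are bad})
 \le2^N\big(2^{-3^{d+1}}e^{-1}\big)^{|{\cal A}|}. \label{pei}
\end{equation}

We next show that a nonzero magnetization requires many bad cells. Let
$B$ be good. Choose a random tree in $Q=Q(B)$ by picking, at each step,
two of the $32^{d+1}$ cubes that tile the parent. Each leaf is then
uniformly distributed over the tiles in (i). Since (i) and (ii) fail,
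$|\eta_Q|\ge6\theta$. Let $\zeta_B$ be the sign of $\eta_Q$.

If $B'$ is good and adjacent to $B$, then $Q(B)$ and $Q(B')$ have trees
with the same leaves, all inside $B$. Thus
$|\eta_{Q(B)}-\eta_{Q(B')}|\le2\theta$, and $\zeta_B=\zeta_{B'}$.
Moreover, every long loop meeting $B$ has spin $\zeta_B$. Otherwise the
sum of $\eta_\Gamma\eta_b$ over its tree would be at most $-5\theta n$,
and dropping at most $\theta n$ irregular leaves would give (iv).

Now reset the spin of each short loop that meets a good cell $B$ to
$\zeta_B$. This is consistent, because the cells met by a short loop are
pairwise adjacent. It leaves $M=\frac12\sum_x(-1)^x\eta_x$ unchanged.
Indeed, the sum of $(-1)^x$ over a time slice of any loop is independent
of time, and a short loop misses some times altogether.

In the new history each good cell is a perfect N\'eel block with even
sides. It has zero magnetization and no spin flips. Each flip involves
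two neighboring sites and conserves their magnetization. So the
magnetization of each connected component of bad cells is constant in
time, and it vanishes unless the component meets the first time layer.
The union ${\cal A}$ of the components that do meet this layer thus
carries magnetization $M$ at all times. It follows that
$|{\cal A}|\ge|M|\beta/\ell^{d+1}$.

There are at most $2^{N+3^{d+1}i}$ possible sets ${\cal A}$ with $i$
cells. For one can find ${\cal A}$ by testing the cells of the first
layer, and then the neighbors of each cell found. By Eq.~(\ref{pei}),
\begin{equation}
 2^{-N}e^{-\beta(E_M-E_g)}\le\mathbb P(M)
 \le2\cdot4^Ne^{-|M|\beta/\ell^{d+1}}.
\end{equation}
Letting $\beta\to\infty$ at fixed $L$ gives Eq.~(\ref{gap}) with
$\mu=\ell^{-d-1}$. Since $\ell=rn^5$ and $\tau\ge c\epsilon$, this proves
(A).

We turn to (B). We first extend the sum rule of Kennedy, Lieb, and
Shastry \cite{kls} to all states with $\langle H\rangle\le E_g+\delta N$.
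Estimates of this kind for low-energy states also appear in
Ref.~\cite{ms}. Let $u$ and $v$ be the bond averages of
$\langle Z_xZ_y\rangle$ and $\frac12\langle X_xX_y-Y_xY_y\rangle$, so
that $\langle H\rangle=-\frac14dN(\Delta u+2v)$. Let $\bar v>0$ be an
upper bound for $v$. Write $\int_k=N^{-1}\sum_k$ and
$\gamma_k=d^{-1}\sum_i\cos k_i$. The structure factor $S_k\ge0$ of $Z$
satisfies $\int_kS=1$ and $\int_k\gamma S=u$.

Let $a$ and $b$ be convolution operators whose symbols are nonnegative,
have the lattice symmetry, and vanish at $k=0$. Measure the vector $aZ$
with unit Gaussian noise, using the operators
$(2\pi)^{-N/4}e^{-|y-aZ|^2/4}$. On average over the outcome $y$, this
leaves $u$ unchanged and multiplies $v$ by $\exp[-\int_ka^2(1+\gamma)]$.
In the state with outcome $y$, apply Eq.~(\ref{gd}) with the gradient $g$
for which the left side is $\sum_x(by)_xZ_x$. Averaging over $y$ gives
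\begin{equation}
 \int_kabS\le\delta+\int_k\Big[\frac{d\bar v}2a^2(1+\gamma)
 +\frac{b^2(1+a^2S)}{\Delta d(1-\gamma)}\Big].
\end{equation}
Set $a=b=0$ unless $\gamma_k>0$ and $|k|\ge c/R$. Elsewhere take
$ab=\sqrt\delta\,\gamma_k$ and optimize $a/b$. For small $c$, the modes
with $|k|<c/R$ enter $N^{-1}\sum_x\langle Z_{x,R}^2\rangle$ with weight
at least $\frac12$. Hence, as $L\to\infty$,
\begin{equation}
 \frac2N\sum_x\langle Z_{x,R}^2\rangle\ge
 u-I_d\sqrt{\frac{2\bar v}\Delta}-C_R\sqrt\delta-o(1), \label{sum}
\end{equation}
where $I_d$ is the Brillouin-zone average of
$\max(\gamma,0)[(1+\gamma)/(1-\gamma)]^{1/2}$. It is known
\cite{dls,kls} that $I_2<0.65$ and that $I_d\le I_3<0.36$ for $d\ge3$.

For $d\ge3$, the N\'eel trial state gives $\Delta u+2v\ge\Delta-C\delta$.
A global rotation exchanging the $z$ axis with a transverse axis cannot
take the energy below $E_g$, so $\epsilon(v-u)\le C\delta$. Up to errors
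$C\delta/\epsilon$, therefore, $v\le u$ and $u\ge\frac13$. Since
$u-0.36\sqrt{2u}>0.03$ for $u\ge\frac13$, Eq.~(\ref{sum}) gives
$P(R,c_R\epsilon)$.

For $d=2$, apply the commuting gates $e^{-i\varphi X_xY_y/2}$, with $x$
even and $y$ odd, to all bonds of the N\'eel state. This trial state has
$u=\cos^6\varphi$ and $v=\sin\varphi\cos^3\varphi$. Taking
$\sin\varphi=0.2$, we find that every low-energy state has
\begin{equation}
 \Delta u+2v\ge0.8847\Delta+0.3762-2\delta. \label{var}
\end{equation}

A bound in the other direction comes from the Heisenberg model. In
Eq.~(\ref{rot}), neighboring columns are coupled by terms $-O\otimes O$
with $O$ real, namely multiples of $X$, $Z$, and $iY$. A Trotter
decomposition with alternating links thus writes the partition function
as a limit of traces ${\rm Tr}\,({\cal T}{\cal T}^{\sf T})^{L_1/2}$. Here
${\cal T}$ is a real matrix independent of the number $L_1$ of columns.
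The trace for $L_1=4j$ is at most the $j$th power of that for $L_1=4$.
Applying this in both directions shows that the limiting energy per spin
is at least that of the $4\times4$ torus. At $\Delta=1$ exact
diagonalization gives $-0.70178$ for the latter \cite{szp}. So every
state on a large torus has $u+2v\le1.404$.

With Eq.~(\ref{var}), this gives $u\ge0.526$ and $v\le0.439$ for
$\Delta\ge1.4$ and small $\delta$. Then
$u-I_2\sqrt{2\bar v/\Delta}>0.01$ for $\bar v=0.439$, and $P(R,c_R)$
follows.

Near $\Delta=1$ on the square lattice we use the following result of
Ref.~\cite{cha}, in the form of Corollary~1.3 of Ref.~\cite{ms}. Take any
translation-invariant state that minimizes the Heisenberg energy density,
and average it over spin rotations, lattice symmetries, and time
reversal. Then the structure factor of one spin component has an atom of
weight at least $0.00076$ at $(\pi,\pi)$.

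Let $\Omega_R$ be the sum, over the three components, of the squared
staggered averages of $2{\bf s}$ in a cube of side $R$. Every such
minimizer has $\langle\Omega_R\rangle\ge12\times0.00076>0.009$. Our
low-energy states exceed the Heisenberg ground-state energy by at most
$(\delta+\epsilon)N$. As $\delta+\epsilon\to0$ and $L\to\infty$, every
local limit of their translation averages is a minimizer. By compactness,
the translation average of $\langle\Omega_R\rangle$ exceeds $0.008$ once
$\delta+\epsilon\le c_R$ and $L$ is large.

It remains to show that the $z$ component carries its share of this
order. In the basis $X_x=\sigma_x$, the operator $Z_xZ_y$ flips two
spins, $\sigma\to\sigma^{xy}$, and $Y_xY_y=-X_xX_yZ_xZ_y$. The
off-diagonal entries of $-H$ are
$t_e(\sigma)=\frac14(\Delta+\sigma_x\sigma_y)\ge\epsilon/4$. Let $\psi$
be a real unit vector of energy at most $E_g+\kappa^2N$, where
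$0<\kappa\le\frac18$, and put $\pi=\psi^2$. We claim that
\begin{equation}
 \sum_e\pi\{\sigma:\psi(\sigma^e)/\psi(\sigma)<\kappa\}
 \le C\kappa N/\epsilon. \label{har}
\end{equation}
Replacing $\psi$ by $|\psi|$ lowers the energy by at least
$\epsilon\kappa/2$ times the contribution of ratios below $-\kappa$. That
contribution therefore obeys Eq.~(\ref{har}).

For ratios in $[-\kappa,\kappa]$, flip every bond independently with
probability $16\kappa^2$. This turns $\pi$ into a distribution $\pi'$,
and we use $\sqrt{\pi'}$ as a trial vector. The diagonal energy changes
by at most $C\kappa^2N$. The quantity
$\sum_\sigma t_e(\sigma)[\pi(\sigma)\pi(\sigma^e)]^{1/2}$ is concave in
$\pi$ and invariant under flips of bonds disjoint from $e$. So flips of
all bonds other than $e$ reduce it by at most $C\kappa^2$. The flip of
$e$ raises $\pi(\sigma)\pi(\sigma^e)$ by
$16\kappa^2(1-16\kappa^2)[\pi(\sigma)-\pi(\sigma^e)]^2$. When
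$\pi(\sigma^e)\le\kappa^2\pi(\sigma)$, this raises its square root by at
least $2\kappa\pi(\sigma)$. The trial energy cannot fall below $E_g$, and
Eq.~(\ref{har}) follows.

Now fix a nonzero displacement $\rho$ between two sites of an $R$-cube,
and a path of at most $2R$ bonds from $0$ to $\rho$. Translate the path
to start at $x$, and flip its bonds in order. For $\epsilon\le\frac12$
put $\kappa_i=\epsilon^{3^i}$ and $\delta_1=\kappa_{2R}^2$, and let
$\psi$ have energy at most $E_g+\delta_1N$. Say that step $i$ fails if it
multiplies the amplitude by less than $\kappa_i$. By Eq.~(\ref{har}), the
$\pi$-weight of the configurations that first fail at step $i$, averaged
over $x$, is at most
\[
 (\kappa_1\cdots\kappa_{i-1})^{-2}\,C\kappa_i/\epsilon=C\epsilon^2.
\]
If no step fails, $\psi(\sigma)$ and $\psi(\sigma^{x,x+\rho})$ have the
same sign. The matrices $Z_xZ_y\pm Y_xY_y$ have entries 0 or 2, so only
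pairs of opposite sign contribute negatively to their expectations.
Using $2|\psi\psi'|\le\psi^2+\psi'^2$, we obtain
\begin{equation}
 \frac1N\sum_x(Z_xZ_{x+\rho}\pm Y_xY_{x+\rho})\ge
 -C_R\epsilon^2-\frac{2(H-E_g)}{\delta_1N}. \label{dom}
\end{equation}
For vectors of higher energy this is trivial, and both sides are real
matrices, so it is an operator inequality. By the symmetry about the $z$
axis it also holds with $X$ in place of $Y$.

Take $\delta=\delta_1\epsilon^2$ and sum over pairs of sites in the cube.
The translation average of $\langle\Omega_R\rangle$ is then at most
$3N^{-1}\sum_x\langle Z_{x,R}^2\rangle+C_R\epsilon^2$. This gives
Eq.~(\ref{P}) for small $\epsilon$ and completes the proof of (B).

Finally, we prove the upper bound in Eq.~(\ref{two}) by a standard
combination of sum rules and the uncertainty relation \cite{sr}. In the
ground state, Eq.~(\ref{gd}) implies $S_k\le C/|k|$ for $k\ne0$
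\cite{kls}. This bound is integrable. If $R$ is fixed large enough, the
nonzero modes therefore contribute less than $0.001$ in Eq.~(\ref{P}).
Thus ${\cal Z}=\sum_xZ_x$ has $\langle{\cal Z}^2\rangle\ge0.001N^2$,
which is N\'eel order.

Let $A_1=2\sum_xs^x_x$, $A_2=2\sum_x(-1)^xs^y_x$, and
$A_3=\frac12(A_2{\cal Z}+{\cal Z}A_2)$. Each maps the ground state into
the sectors $M=\pm1$, so
\begin{equation}
 (E_1-E_g)\langle A_i^2\rangle\le
 \tfrac12\langle[A_i,[H,A_i]]\rangle. \label{fs}
\end{equation}
For $i=1,2,3$ the right side is at most $C\epsilon N$, $CN$, and $CN^3$
respectively; the factor $\epsilon$ arises because $A_1$ commutes with
the Heisenberg Hamiltonian. By Eq.~(\ref{gap}),
$\langle A_2^2\rangle\le CN/\mu$. Since
$[A_1,A_3]=2i({\cal Z}^2-A_2^2)$, for large $L$ we have
\[
 \langle A_1^2\rangle\langle A_3^2\rangle\ge
 \langle{\cal Z}^2-A_2^2\rangle^2\ge cN^4.
\]
Hence $(E_1-E_g)^2\le C\epsilon$, and the theorem is proved.

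In conclusion, the spin gap of the square-lattice model persists down to
the isotropic point and closes there. The gapped N\'eel phase therefore
ends at $\Delta_c=1$, rather than at the extrapolated value of
Ref.~\cite{bhx}. The power-law bounds also confirm the contrast with the
chain drawn in that work, since the gap of the chain vanishes faster than
any power of $\Delta-1$ \cite{dcg}.

Several questions remain. On the square lattice the interval
$1+\epsilon_0<\Delta<1.4$ is not covered, and $\epsilon_0$ is not
explicit. By (A), the only missing input there is the order property
(\ref{P}). Our exponent $p$ is very large, whereas spin-wave theory
predicts that the upper bound in Eq.~(\ref{two}) is sharp. We have not
bounded excitations within the sector $M=0$, nor determined the exponent
of the anisotropic susceptibility studied in Ref.~\cite{bhx}.

\end{document}
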